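\documentclass{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}

\begin{document}

\begin{abstract}
We prove Kohnen's Ramanujan--Petersson conjecture for the Fourier--Jacobi coefficients of Siegel cusp forms of degree 4: if the weight is $k$, then $\langle\phi_m,\phi_m\rangle\ll m^{k-1+\epsilon}$. The exponent is optimal. In degree 3 we obtain the exponent $k-3/4$. The main tool is a bound for integrals of Jacobi forms of matrix index along horocycles that is uniform in the index.
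\end{abstract}

\title{Kohnen's Conjecture on Fourier--Jacobi Coefficients in Degree Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A basic problem about a cusp form is to determine the size of its Fourier coefficients. For holomorphic forms on $\SL_2(\Z)$, Deligne's theorem says that no coefficient is much larger than the average given by the Rankin--Selberg method. In higher rank, each parabolic subgroup gives its own expansion and one can ask the same question for each of them. The coefficients are in general no longer Hecke eigenvalues, so bounds for the latter do not answer it.

We study this question for the Fourier--Jacobi expansion of Siegel modular forms, and refer to \cite{Klingen} for the general theory. Let $S_k^{(n)}$ be the space of cusp forms of integral weight $k$ for $\Sp_{2n}(\Z)$, with $n\geq2$, and let $g=n-1$. We write a point of the Siegel upper half-space $\HH^{(n)}$ as
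\begin{equation}\label{eqBlocks}
Z=\begin{pmatrix}\tau'&z\\z^t&\tau\end{pmatrix},\qquad\tau'\in\HH^{(g)},\quad z\in\C^g,\quad\tau\in\HH.
\end{equation}
A form $F\in S_k^{(n)}$ has an expansion $F(Z)=\sum_{m\geq1}\phi_m(\tau',z)e(m\tau)$, where $\phi_m$ is a Jacobi cusp form of index $m$. With $\tau'=X'+iY'$ and Lebesgue measure $dz$, its Petersson norm is given by
$$\langle\phi_m,\phi_m\rangle:=\int_{(\Sp_{2g}(\Z)\ltimes\Z^{2g})\backslash(\HH^{(g)}\times\C^g)}|\phi_m(\tau',z)|^2\det(Y')^{k-n-1}e^{-4\pi mY'^{-1}[\Im z]}\,dX'\,dY'\,dz.$$
Hecke's argument gives $\langle\phi_m,\phi_m\rangle\ll_Fm^k$. Kohnen conjectured that
\begin{equation}\label{eqConjecture}
\langle\phi_m,\phi_m\rangle\ll_{F,\epsilon}m^{k-1+\epsilon},
\end{equation}
see \cite{Kohnen93}, Conjecture 2, and \cite{KumarPaul} for the statement in arbitrary degree. This is known as the Ramanujan--Petersson conjecture for Fourier--Jacobi coefficients. The exponent cannot be lowered, because for $F\neq0$ one has $\langle\phi_m,\phi_m\rangle\gg_Fm^{k-1}$ for infinitely many $m$ \cite{Kohnen11,GunKumar}. Our main result is the conjecture in degree 4.

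\begin{theorem}\label{thmFour}
Let $k$ be any integer, $F\in S_k^{(4)}$ and $\epsilon>0$. For all $m\geq1$, we have
$$\langle\phi_m,\phi_m\rangle\ll_{F,\epsilon}m^{k-1+\epsilon}.$$
\end{theorem}

Apart from one form of weight 8, for which the bound is known, this is a case of the following estimate. We keep the degree general because it shows where the number 4 comes from.

\begin{theorem}\label{thmGeneral}
Let $n\geq3$, $k>2n$, $F\in S_k^{(n)}$ and $\epsilon>0$. For all $m\geq1$, we have
$$\langle\phi_m,\phi_m\rangle\ll_{F,\epsilon}m^{k-1+\epsilon}+m^{k-n/4+\epsilon}.$$
\end{theorem}

In degree 3 there are no non-zero cusp forms with $k\leq6$ \cite{DukeImamoglu}, so we get the exponent $k-3/4+\epsilon$ for every cusp form. This falls short of \eqref{eqConjecture} by a factor $m^{1/4}$. We make no claim in degree 2, nor for $n\geq5$ and $k\leq2n$.

The classical approach to \eqref{eqConjecture} uses the Dirichlet series $\sum_m\langle\phi_m,\phi_m\rangle m^{-s}$ of Kohnen and Skoruppa \cite{KohnenSkoruppa}, generalized to higher degree by Yamazaki \cite{Yamazaki}. Applying Landau's method to it, Kohnen \cite{Kohnen92} obtained the exponent $k-4/9+\epsilon$ in degree 2. In degree $n$ that method gives $k-\frac{2n}{4n+1}+\epsilon$, which is always larger than $k-1/2$. Recently Wang and Yi \cite{WangYi} reached $k-2/3+\epsilon$ in degree 2, using torsion points and the Ramanujan bound for holomorphic forms on $\GL_2$. The conjecture itself was proved for Saito--Kurokawa lifts by Kohnen and Sengupta \cite{KohnenSengupta} and for Ikeda lifts by Kumar and Paul \cite{KumarPaul}. For these lifts the Dirichlet series is an explicit Euler product \cite{KohnenSkoruppa,KatsuradaKawamura}. No such formula is available for a general form. In degree 2, for example, the norm is instead expected to be an average of central values of $L$-functions on $\GL_5\times\GL_2$, see \cite{PPSS}.

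The proof compares two different Fourier--Jacobi expansions of $F$. We first bound $\langle\phi_m,\phi_m\rangle$ by a fixed Fourier coefficient, say at $T_0$, of a Poincar\'e series built from $\phi_m$. In the spirit of Kitaoka \cite{Kitaoka}, we sort the terms of this series by the lower left block of the symplectic matrix. Each non-diagonal term then involves a coefficient $\psi_M$ of $F$ whose index $M$ is a matrix of size $n-1$, namely the restriction of $T_0$ to a rational hyperplane. These are the Jacobi forms used by B\"ocherer and Kohnen in \cite{BoechererKohnen}. About $m^{n/2}$ hyperplanes contribute and very few of them give equivalent matrices $M$. Parseval's identity in the variable $M$ should therefore save a factor $m^{n/4}$ over Hecke's bound. For $n=4$, this is exactly the saving required.

The difficulty is that Parseval's identity controls the mean square of $\psi_M$ over a complex torus, whereas we need $\psi_M$ on a long horocycle that depends on $M$. We can afford no power loss when passing from one to the other. We show that the close returns of this horocycle correspond to short vectors of the fixed form $T_0$, so that they can be counted uniformly in $M$. The proof of Theorem \ref{thmGeneral} uses neither Hecke operators nor bounds for exponential sums.

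In Section \ref{secNorm}, we introduce the Poincar\'e series and reduce both theorems to a bound for its non-diagonal term. Section \ref{secLemmas} contains the mean square estimate and the bound for horocycle integrals. We combine them in Section \ref{secNonDiagonal}. Appendix \ref{appSections} gives the count of hyperplane sections of a quadratic form that is needed in Section \ref{secLemmas}.

\subsection{Notations and normalizations}
We write $e(z)=e^{2\pi iz}$ and $A[B]=B^tAB$. For a real positive definite matrix $M$ and a complex vector $z$, we put $|z|_M^2=M[\Re z]+M[\Im z]$. This is a Hermitian norm. The set of positive definite half-integral matrices of size $n$ is $\mathcal P_n$. Note that $T[P]\geq1$ for all $T\in\mathcal P_n$ and $0\neq P\in\Z^n$. The standard fundamental domain of $\SL_2(\Z)\backslash\HH$ is $\mathcal F$, and $d\mu$ is the usual invariant measure on $\HH$ or $\HH^{(n)}$.

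The Fourier coefficients of $F$ are $a_F(T)$, $T\in\mathcal P_n$. We decompose $T$ as
\begin{equation}\label{eqT}
T=\begin{pmatrix}M&R/2\\R^t/2&t\end{pmatrix},\qquad\alpha=\tfrac12M^{-1}R,\qquad S=t-M[\alpha]=\frac{\det T}{\det M},
\end{equation}
with $M\in\mathcal P_g$ and $R\in\Z^g$. For $\lambda\in\R^g$ and $d\in\R$, we then have
\begin{equation}\label{eqSquare}
T\left[\begin{pmatrix}\lambda\\d\end{pmatrix}\right]=M[\lambda+d\alpha]+Sd^2.
\end{equation}
The second Fourier--Jacobi expansion of $F$ is
$$F(Z)=\sum_{M\in\mathcal P_g}\psi_M(\tau,z)e(\tr(M\tau')),\qquad\psi_M(\tau,z)=\sum_{R,t}a_F(T)e(t\tau+R^tz).$$

Let $f$ be a function on $\HH\times\C^g$ and let the index $M$ be given. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\R)$, $j=c\tau+d$ and $l\in\R^g$, we define
\begin{align*}
(f|\gamma)(\tau,z)&:=j^{-k}e(-cM[z]/j)f(\gamma\tau,z/j),\\
(f|[l])(\tau,z)&:=e(M[l]\tau+2l^tMz)f(\tau,z+l\tau),\\
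f^*(\tau,z)&:=|f(\tau,z)|(\Im\tau)^{k/2}\exp(-2\pi M[\Im z]/\Im\tau).
\end{align*}
The function $f^*$ is the invariant absolute value of $f$, in the sense that
\begin{equation}\label{eqStar}
(f|\gamma)^*(\tau,z)=f^*(\gamma\tau,z/j),\qquad(f|[l])^*(\tau,z)=f^*(\tau,z+l\tau).
\end{equation}
The form $\psi_M$ is invariant under $\gamma\in\SL_2(\Z)$, under $[l]$ for $l\in\Z^g$ and under integral translations of $z$. So $\psi_M^*(\tau,\cdot)$ is periodic modulo $\Lambda_\tau=\Z^g\tau+\Z^g$. We denote its mean square by
$$E_M(\tau):=(\Im\tau)^{-g}\int_{\C^g/\Lambda_\tau}\psi_M^*(\tau,z)^2dz.$$

Implied constants may depend on $F$ (hence on $n$ and $k$), on $\epsilon$ and on the fixed matrix $T_0$ introduced below. The value of $\epsilon$ can differ between two occurrences.

\section{Petersson norm}\label{secNorm}
Except in Subsection \ref{secSmallWeights}, we assume from now on that $n\geq3$ and $k>2n$.

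\subsection{Poincar\'e series}
Let $F_m(Z)=\phi_m(\tau',z)e(m\tau)$ and let $\Gamma^J\subset\Sp_{2n}(\Z)$ be the subgroup of matrices with last row $(0,\dots,0,1)$. It commutes with the real translations of $\tau$, so it fixes $F_m$. The cosets $\Gamma^J\backslash\Sp_{2n}(\Z)$ correspond, by taking the last row, to the primitive row vectors $v\in\Z^{2n}$. We define
$$F_{m,v}:=F_m|_k\gamma_v,\qquad G:=\sum_{v\text{ primitive}}F_{m,v},$$
where $\gamma_v\in\Sp_{2n}(\Z)$ has last row $v$. Note that $F_{m,v}|_k\gamma=F_{m,v\gamma}$ for $\gamma\in\Sp_{2n}(\Z)$.

\begin{lemma}\label{lemPoincare}
The series $G$ converges absolutely and locally uniformly to an element of $S_k^{(n)}$. For some $C>0$ depending only on $n$ and $k$, we have
$$\langle G,F\rangle=Cm^{n-k}\langle\phi_m,\phi_m\rangle.$$
\end{lemma}

\begin{proof}
Let $h(Z)=\det(\Im Z)/\det(Y')=\Im\tau-Y'^{-1}[\Im z]$. The function $|F|\det(\Im Z)^{k/2}$ is bounded, and therefore so is $|F_m|\det(\Im Z)^{k/2}$. For fixed $\tau'$ and $z$, the latter is proportional to $h^{k/2}e^{-2\pi mh}$. Comparing with its value at $h=1/m$, we get
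\begin{equation}\label{eqMajorant}
|F_m(Z)|\det(\Im Z)^{k/2}\ll(mh)^{k/2}e^{-2\pi mh}.
\end{equation}
Since $h(\gamma_vZ)^{-1}$ is a positive definite quadratic form in $v\in\Z^{2n}$, the series is majorized by an Epstein zeta function at $k/2>n$. Hence $G$ is a holomorphic modular form of weight $k$.

In the coordinates $(\tau',z,\Re\tau,h)$, we have
$$d\mu=\det(Y')^{-n-1}dX'\,dY'\,dz\cdot d(\Re\tau)\,h^{-n-1}dh,$$
and the first factor gives finite volume to the quotient by $\Sp_{2g}(\Z)\ltimes\Z^{2g}$. So the right-hand side of \eqref{eqMajorant} is integrable on $\Gamma^J\backslash\HH^{(n)}$, and $|G|\det(\Im Z)^{k/2}$ is integrable on $\Sp_{2n}(\Z)\backslash\HH^{(n)}$. The average of $G$ over $\Re\tau$ is its image under the Siegel $\Phi$-operator. Because $\int_1^\infty h^{k/2-n-1}dh$ diverges, integrability on a Siegel set forces this image to vanish. Thus $G$ is a cusp form. Finally, we unfold and integrate over $\Re\tau$. Up to a positive constant, $\langle G,F\rangle$ equals
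$$\int_{\Gamma^J\backslash\HH^{(n)}}|F_m|^2\det(\Im Z)^kd\mu=\langle\phi_m,\phi_m\rangle\int_0^\infty h^{k-n-1}e^{-4\pi mh}dh,$$
which gives the formula.
\end{proof}

\subsection{Fourier expansion}
Fix $T_0\in\mathcal P_n$. Let $w$ run over the primitive vectors of $\Z^n$ modulo $\pm1$. For each of them, choose $U_w\in\SL_n(\Z)$ with last row $w^t$ and put $T_w=T_0[U_w^{-1}]$. The upper left block $M_w$ of $T_w$ is the restriction of $T_0$ to the lattice $\{P\in\Z^n\mid w^tP=0\}$. By Cramer's rule,
\begin{equation}\label{eqDetM}
\det M_w=\det(T_0)\,T_0^{-1}[w]\asymp|w|^2.
\end{equation}
For $l\in\Q^g$, let $\delta=\delta(l)$ be the least positive integer with $\delta l\in\Z^g$. We define
\begin{equation}\label{eqPsil}
\psi_{M,l}(\tau,z):=\sum_{\substack{R,t\\t+R^tl+M[l]=m/\delta^2}}a_F\begin{pmatrix}M&R/2\\R^t/2&t\end{pmatrix}e(t\tau+R^tz).
\end{equation}

\begin{lemma}\label{lemExpansion}
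We have
\begin{equation}\label{eqExpansion}
a_G(T_0)=a_F(T_0)\,\#\{P\in\Z^n\text{ primitive}\mid T_0[P]=m\}+\sum_w\mathcal B(T_w).
\end{equation}
Here, for $T$ as in \eqref{eqT} and any fixed values of $\Im\tau>0$ and $\Im z$,
\begin{equation}\label{eqB}
\mathcal B(T)=\int_0^1\int_{[0,1]^g}\sum_\gamma\sum_{l\in\Q^g}(\psi_{M,l}|\gamma)(\tau,z)\,e(-t\tau-R^tz)\,d(\Re z)\,d(\Re\tau).
\end{equation}
The sum contains one matrix $\gamma\in\SL_2(\Z)$ for each coprime bottom row $(c,d)$ with $c\neq0$. The integrand has period 1 in each variable.
\end{lemma}

\begin{proof}
Write $v=(v_1,v_2)$ with row vectors $v_1,v_2\in\Z^n$. If $v_1=0$, we can take $\gamma_v=\operatorname{diag}(U,U^{-t})$, where $U\in\SL_n(\Z)$ and $U^{-t}$ has last row $v_2$. Since $a_F(T[U])=a_F(T)$, we get
\begin{equation}\label{eqRankZero}
F_{m,(0,v_2)}(Z)=\sum_{T[v_2^t]=m}a_F(T)e(\tr(TZ)).
\end{equation}
This gives the first term of \eqref{eqExpansion}.

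Let $G_w$ be the sum of the $F_{m,v}$ for which $v_1$ is a non-zero multiple of $w^t$. It is invariant under integral translations of $Z$, because these do not change $v_1$. If $e_n$ is the last standard basis vector, then $G_w(Z)=G_{e_n}(U_wZU_w^t)$. So the coefficient of $G_w$ at $T_0$ is the coefficient of $G_{e_n}$ at $T_w$.

The vectors occurring in $G_{e_n}$ can be written uniquely as
$$v=(0,\dots,0,\delta c,\ \lambda^t,\delta d),\qquad c\neq0,\quad\gcd(c,d)=1,\quad\delta\geq1,\quad\lambda\in\Z^g,\quad\gcd(\lambda,\delta)=1.$$
We embed $\SL_2(\Z)$ in $\Sp_{2n}(\Z)$ using the coordinates $n$ and $2n$. Then $v=(0,\dots,0,\lambda^t,\delta)\gamma$, and $\gamma$ maps $(\tau',z,\tau)$ to $(\tau'-czz^t/j,\,z/j,\,\gamma\tau)$. With $l=\lambda/\delta$, Equation \eqref{eqRankZero} gives
$$F_{m,v}(Z)=\sum_{M\in\mathcal P_g}(\psi_{M,l}|\gamma)(\tau,z)e(\tr(M\tau')).$$
Hence the coefficient of $G_{e_n}$ at $T$ is $\mathcal B(T)$. All interchanges are justified by Lemma \ref{lemPoincare}.
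\end{proof}

We call the two parts of \eqref{eqExpansion} the diagonal and the non-diagonal term. The diagonal term is trivially $O(m^{n/2})$. The following bound is proved in Section \ref{secNonDiagonal}.

\begin{proposition}\label{proNonDiagonal}
We have
$$\sum_w|\mathcal B(T_w)|\ll m^{3n/4+\epsilon}+m^{n-1+\epsilon}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmGeneral}]
The space $S_k^{(n)}$ has finite dimension. So the functional $\langle\cdot,F\rangle$ is a finite linear combination of Fourier coefficients, which does not depend on $m$. By Lemma \ref{lemPoincare}, there is a finite set $\mathcal T\subset\mathcal P_n$ such that
$$\langle\phi_m,\phi_m\rangle\ll m^{k-n}\sum_{T_0\in\mathcal T}|a_G(T_0)|$$
for all $m$. We conclude with Lemma \ref{lemExpansion} and Proposition \ref{proNonDiagonal}.
\end{proof}

\subsection{Small weights}\label{secSmallWeights}
\begin{proof}[Proof of Theorem \ref{thmFour}]
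For $k\geq9$, this is Theorem \ref{thmGeneral}. It is known that $S_k^{(4)}=0$ for $k\leq7$ and that $\dim S_8^{(4)}=1$, see \cite{PoorYuen}, \cite{DukeImamoglu} and \cite{ChenevierTaibi}. The last space is thus spanned by the Ikeda lift \cite{Ikeda} of the elliptic cusp form $\Delta$ of weight 12, and the bound for this form is contained in \cite{KumarPaul}. Explicitly, the main theorem of \cite{KatsuradaKawamura} reads in this case
$$\sum_{m\geq1}\frac{\langle\phi_m,\phi_m\rangle}{m^s}=\langle\phi_1,\phi_1\rangle\,\zeta(s-7)\,\frac{\zeta(s-4)L(s,\Delta)}{\zeta(2s-8)}.$$
The last fraction is a Dirichlet series that converges absolutely at $s=7$. Therefore $\langle\phi_m,\phi_m\rangle\ll m^7$.
\end{proof}

\section{Technical lemmas}\label{secLemmas}

\subsection{Mean square over the index}
\begin{lemma}\label{lemParseval}
Uniformly in $M\in\mathcal P_g$, $\tau\in\HH$, $z\in\C^g$ and $D>0$, we have
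\begin{equation}\label{eqTrivial}
\psi_M^*(\tau,z)\ll(\det M)^{k/2}
\end{equation}
and
\begin{equation}\label{eqParseval}
\sum_{\substack{M\in\mathcal P_g/\GL_g(\Z)\\D\leq\det M<2D}}\frac{E_M(\tau)}{(\det M)^k}\ll1.
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be a real positive definite matrix of size $g$. In \eqref{eqBlocks}, we choose $Y'=V+(\Im z)(\Im z)^t/\Im\tau$, so that $\det(\Im Z)=\Im\tau\cdot\det V$. Parseval's identity in $X'$ and the boundedness of $|F|\det(\Im Z)^{k/2}$ give
\begin{equation}\label{eqBessel}
\sum_{M\in\mathcal P_g}\psi_M^*(\tau,z)^2(\det V)^ke^{-4\pi\tr(MV)}\ll1.
\end{equation}
Keeping one term and taking $V=M^{-1}$, we obtain \eqref{eqTrivial}.

Next we average \eqref{eqBessel} over $z\in\C^g/\Lambda_\tau$. For $U\in\GL_g(\Z)$ we have $\psi_{M[U]}(\tau,z)=\pm\psi_M(\tau,Uz)$, so $E_M(\tau)$ only depends on the class of $M$. We integrate over the matrices $V$ with $\frac1{2D}\leq\det V\leq\frac2D$, modulo $\GL_g(\Z)$, against the invariant measure $d^*V=(\det V)^{-(g+1)/2}dV$. This region has a finite volume that does not depend on $D$. After unfolding, we get
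$$\sum_{M\in\mathcal P_g/\GL_g(\Z)}\frac{E_M(\tau)}{\#\Aut(M)}\int_{\frac1{2D}\leq\det V\leq\frac2D}(\det V)^ke^{-4\pi\tr(MV)}d^*V\ll1.$$
Suppose that $D\leq\det M<2D$ and substitute $V\mapsto V[M^{-1/2}]$. The new domain contains $\{1\leq\det V\leq2\}$, so the integral is $\gg(\det M)^{-k}$. Since $\#\Aut(M)$ is bounded in terms of $g$, this proves \eqref{eqParseval}.
\end{proof}

\begin{lemma}\label{lemSumW}
Uniformly in $\tau\in\HH$ and $W\geq1$, we have
$$\sum_{|w|\leq W}\frac{E_{M_w}(\tau)^{1/2}}{(\det M_w)^{k/2}}\ll W^{n/2+\epsilon}.$$
\end{lemma}

\begin{proof}
By \eqref{eqDetM}, we have $1\ll\det M_w\ll W^2$. By Lemma \ref{lemSections}, each class in $\mathcal P_g/\GL_g(\Z)$ occurs $O(W^\epsilon)$ times among the $M_w$. Applying \eqref{eqParseval} in dyadic ranges, we see that the sum of the squares of the terms is $O(W^\epsilon)$. There are $O(W^n)$ terms, so the Cauchy--Schwarz inequality gives the result.
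\end{proof}

\subsection{Horocycle integrals}
For $N>0$, $l\in\R^g$ and $\zeta\in\C^g$, we define
$$\mathcal H_M(N,l,\zeta):=\sup_{x_0\in\R}\int_{x_0}^{x_0+1}\psi_M^*\left(x+\frac iN,\ \zeta+l\left(x+\frac iN\right)\right)dx.$$
We bound this in terms of
$$J_M(X):=\int_{\substack{\tau\in\mathcal F\\\Im\tau\leq X}}(\Im\tau)^{n/4}E_M(\tau)^{1/2}d\mu(\tau).$$
The important hypothesis in the next lemma is that the vector $\alpha$ comes from a matrix $T\in\mathcal P_n$.

\begin{lemma}\label{lemHorocycle}
Let $T\in\mathcal P_n$ and let $M,\alpha,S$ be as in \eqref{eqT}. Let $c\neq0$ and $\delta\geq1$ be integers, $q=|c|\delta$, and let $l,l'\in\delta^{-1}\Z^g$, $\xi\in\C^g$ and $N\geq1$. Put
$$\zeta=-\frac{\alpha+l'}c+\xi,\qquad B=\left(\frac1N+\frac S{c^2}+|\xi|_M^2\right)^{1/2}.$$
Then, with an implied constant that only depends on $n$ and $k$,
$$\mathcal H_M(N,l,\zeta)\ll q^{3/2}(\det M)^{1/2}B\,J_M(2N).$$
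\end{lemma}

\begin{proof}
We begin by replacing the values of $\psi_M^*$ by local averages. Let
$$\mathcal A(\tau,p):=\frac{\det M}{(\Im\tau)^g}\int_{|z-p|_M^2\leq\Im\tau}\psi_M^*(\tau,z)^2dz.$$
Up to a constant depending on $g$, this is the mean of $(\psi_M^*)^2$ over a ball with center $p$. By \eqref{eqStar}, we have $\mathcal A(\gamma\tau,p)=\mathcal A(\tau,j_\gamma p)$ for $\gamma\in\SL_2(\Z)$, where $j_\gamma$ is the automorphy factor at $\tau$.

Let $\tau_0=x+i/N$ and write $\zeta+l\tau_0=u_1\tau_0+u_2$ with $u_1,u_2\in\R^g$. Then $u_1=l+N\Im\xi$. The function $f(\tau,z)=(\psi_M|[u_1])(\tau,z+u_2)$ is holomorphic and satisfies $f^*(\tau,z)=\psi_M^*(\tau,z+u_1\tau+u_2)$. In the region $|\tau-\tau_0|\leq\frac1{2N}$, $|z|_M^2\leq\Im\tau$, we have $f^*\asymp N^{-k/2}|f|$. We apply the mean value inequality to $|f(\cdot,0)|$ and then to $|f(\tau,\cdot)|^2$. This gives
$$\psi_M^*(\tau_0,\zeta+l\tau_0)\ll\int_{|\tau-\tau_0|\leq\frac1{2N}}\mathcal A(\tau,u_1\tau+u_2)^{1/2}d\mu(\tau).$$
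With $\kappa=N(\Re\tau-x)\in[-\frac12,\frac12]$, the center $u_1\tau+u_2$ equals
$$z_\kappa(\tau):=l\tau+\zeta+\big(\kappa+i(N\Im\tau-1)\big)\Im\xi.$$
We integrate over $x\in[x_0,x_0+1]$, exchange the integrals and use $\kappa$ as a variable instead of $x$. The point $\tau$ stays in
$$\Omega=\{\tau\in\HH\mid x_0-1\leq\Re\tau\leq x_0+2,\ \tfrac12\leq N\Im\tau\leq\tfrac32\}.$$
Covering $\Omega$ by translates of $\mathcal F$, we obtain
\begin{equation}\label{eqFolded}
\mathcal H_M(N,l,\zeta)\ll\frac1N\sup_{x_0,\kappa}\int_{\mathcal F}\sum_{\substack{\gamma\in\SL_2(\Z)\\\gamma\tau\in\Omega}}\mathcal A(\tau,p_\gamma)^{1/2}d\mu(\tau),\qquad p_\gamma:=j_\gamma z_\kappa(\gamma\tau).
\end{equation}

Now we fix $x_0$, $\kappa$ and $\tau\in\mathcal F$, and we write $Y=\Im\tau$. Let $\gamma=\left(\begin{smallmatrix}a'&b'\\c'&d'\end{smallmatrix}\right)$ occur in the sum. Then
\begin{equation}\label{eqSizej}
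\tfrac23NY\leq|j_\gamma|^2\leq2NY.
\end{equation}
This implies $Y\leq2N$: if $c'\neq0$ we use $|j_\gamma|\geq Y$, and if $c'=0$ we use $|j_\gamma|=1$. Each bottom row belongs to at most four matrices $\gamma$ with $\gamma\tau\in\Omega$. So the number of terms in the sum is
\begin{equation}\label{eqNumberGamma}
\ll\big(1+\sqrt{N/Y}\big)\big(1+\sqrt{NY}\big)\ll N.
\end{equation}
The centers are
\begin{equation}\label{eqCenters}
p_\gamma=l(a'\tau+b')-\frac{\alpha+l'}cj_\gamma+r(j_\gamma),\qquad r(j):=j\xi+\left((\kappa-i)j+\frac{iNY}{\bar j}\right)\Im\xi.
\end{equation}
If $j_1$ and $j_2$ both satisfy \eqref{eqSizej}, then $NY\ll|j_1j_2|$ and hence
\begin{equation}\label{eqLipschitz}
|r(j_1)-r(j_2)|_M\ll|\xi|_M|j_1-j_2|.
\end{equation}

Next we bound the overlap of the balls on the torus $\C^g/\Lambda_\tau$. We claim that, for every $z\in\C^g$,
\begin{equation}\label{eqOverlap}
\#\{(\gamma,\omega)\mid\gamma\tau\in\Omega,\ \omega\in\Lambda_\tau,\ |p_\gamma+\omega-z|_M^2\leq Y\}\ll q^3NB^2Y^{n/2}.
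\end{equation}
Since $NB^2\geq1$, the disc $|j|^2\leq2NY$ is covered by $O(NB^2)$ squares of side $\sqrt Y/B$. We sort the pairs $(\gamma,\omega)$ by the square containing $j_\gamma$ and by the class of $\gamma$ modulo $q$. There are at most $q^3$ such classes, so it suffices to show that each group has $O(Y^{n/2})$ elements.

Fix a pair $(\gamma_0,\omega_0)$ in a group and let $(\gamma,\omega)$ be any pair in the same group. Because $\gamma\equiv\gamma_0\bmod q$, there are $d_1,d_2\in\delta\Z$ with
$$-\frac{j_\gamma-j_{\gamma_0}}c=d_1\tau+d_2.$$
For the same reason, the terms with $l$ and $l'$ in \eqref{eqCenters} contribute an element of $\Lambda_\tau$ to $p_\gamma-p_{\gamma_0}$. Therefore
$$(p_\gamma+\omega)-(p_{\gamma_0}+\omega_0)=(\lambda_1+d_1\alpha)\tau+(\lambda_2+d_2\alpha)+r(j_\gamma)-r(j_{\gamma_0})$$
for some $\lambda_1,\lambda_2\in\Z^g$. The left-hand side has norm at most $2\sqrt Y$. We also have $|j_\gamma-j_{\gamma_0}|\ll\sqrt Y/B$. By \eqref{eqLipschitz} and the definition of $B$, it follows that
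$$|(\lambda_1+d_1\alpha)\tau+(\lambda_2+d_2\alpha)|_M^2\ll Y,\qquad S|d_1\tau+d_2|^2\ll Y.$$
Let $P_1=\binom{\lambda_1}{d_1}$ and $P_2=\binom{\lambda_2}{d_2}$, which are in $\Z^n$. We add the two bounds and use \eqref{eqSquare}. This gives
$$Y^2\,T[P_1]+T[P_1\Re\tau+P_2]=|P_1\tau+P_2|_T^2\ll Y.$$
Distinct points of $\Z^n$ are at distance at least 1 for the norm $|\cdot|_T$. So a ball of radius $\varrho$ contains $O_n((1+\varrho)^n)$ of them. Since $Y\geq\sqrt3/2$, there are $O(1)$ choices for $P_1$ and then $O(Y^{n/2})$ choices for $P_2$. These two vectors determine $j_\gamma$, hence $\gamma$ up to four possibilities, and then $\omega$. This proves \eqref{eqOverlap}.

By periodicity of $\psi_M^*$, the bound \eqref{eqOverlap} gives
$$\sum_{\gamma\tau\in\Omega}\mathcal A(\tau,p_\gamma)\ll q^3NB^2Y^{n/2}\det(M)\,E_M(\tau).$$
With \eqref{eqNumberGamma} and the Cauchy--Schwarz inequality, we get
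$$\sum_{\gamma\tau\in\Omega}\mathcal A(\tau,p_\gamma)^{1/2}\ll Nq^{3/2}(\det M)^{1/2}B\,Y^{n/4}E_M(\tau)^{1/2}.$$
We insert this in \eqref{eqFolded} and recall that only $Y\leq2N$ contributes.
\end{proof}

\section{Non-diagonal term}\label{secNonDiagonal}
In this section, we prove Proposition \ref{proNonDiagonal}. We first fix $w$ and use the notation \eqref{eqT} for $T=T_w$.

\subsection{Choice of the contour}
In \eqref{eqB}, we take
$$\tau=x+iy,\qquad y=1/S,\qquad z=u-\alpha\tau,\qquad u\in\R^g.$$
By periodicity, we can let $u$ run over $[0,1]^g$ for each $x$. Since $\det T=\det T_0$, Equation \eqref{eqDetM} gives
\begin{equation}\label{eqSizey}
y\asymp\det M\asymp|w|^2.
\end{equation}
At these points, the invariant absolute value of $e(t\tau+R^tz)$ is $y^{k/2}e^{-2\pi Sy}=y^{k/2}e^{-2\pi}$. So by \eqref{eqStar},
\begin{equation}\label{eqAbsolute}
|\mathcal B(T)|\ll(\det M)^{-k/2}\int_0^1\int_{[0,1]^g}\sum_\gamma\sum_{l\in\Q^g}\psi_{M,l}^*(\gamma\tau,z/j)\,du\,dx.
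\end{equation}

Consider one term, with $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, $j=c\tau+d$ and $\delta=\delta(l)$. We put
\begin{gather*}
q=|c|\delta,\qquad\nu=\frac m{\delta^2},\qquad x'=x+\frac dc,\qquad u'=u+\frac{d\alpha+l}c,\\
\rho=\frac{|j|^2}y=c^2\left(y+\frac{x'^2}y\right),\qquad\sigma=c^2M[u'].
\end{gather*}
From $\gamma\tau=\frac ac-\frac1{cj}$ and $\tau=\frac{j-d}c$, we compute
\begin{equation}\label{eqZeta}
\zeta:=\frac zj-l\,\gamma\tau=-\frac{\alpha+al}c+\xi,\qquad\xi:=\frac{u'}j.
\end{equation}
This has the shape required in Lemma \ref{lemHorocycle}, with $l'=al$. Moreover, $\Im\zeta=-cu'/\rho$, and so
\begin{equation}\label{eqSizes}
\Im\gamma\tau=\frac1\rho,\qquad M[\Im\zeta]=\frac\sigma{\rho^2},\qquad|\xi|_M^2=\frac\sigma{c^2\rho y}.
\end{equation}

\subsection{Change of height}
We define
$$L:=\max\left(1,\frac{\rho+\sigma}\nu\right),\qquad N:=\frac\rho L.$$
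Note that $N\leq\nu\leq m$.

\begin{lemma}\label{lemHeight}
We have $\psi_{M,l}^*(\gamma\tau,z/j)\leq e^{2\pi}L^{-k/2}\,\mathcal H_M(N,l,\zeta)$.
\end{lemma}

\begin{proof}
The function $\tau_1\mapsto(\psi_M|[l])(\tau_1,\zeta)$ has period $\delta^2$ and its frequencies are the numbers $t+R^tl+M[l]$, with $R,t$ running as in the definition of $\psi_M$. By \eqref{eqPsil}, its term of frequency $\nu$ is
$$(\psi_{M,l}|[l])(\tau_1,\zeta)=\Psi\,e(\nu\tau_1),$$
where $\Psi$ does not depend on $\tau_1$. Taking $\tau_1=\gamma\tau$ and using \eqref{eqStar} and \eqref{eqSizes}, we get
$$\psi_{M,l}^*(\gamma\tau,z/j)=|\Psi|\,\rho^{-k/2}\exp\left(-2\pi\frac{\nu+\sigma}\rho\right).$$
On the other hand, we can compute the Fourier coefficient $\Psi$ on the line $\Im\tau_1=1/N$. This gives
$$|\Psi|\,N^{-k/2}\exp\left(-2\pi\left(\frac\nu N+\frac{N\sigma}{\rho^2}\right)\right)\leq\mathcal H_M(N,l,\zeta).$$
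It remains to compare the exponents. We have
$$\frac\nu N+\frac{N\sigma}{\rho^2}-\frac{\nu+\sigma}\rho=\frac{(L-1)(\nu L-\sigma)}{L\rho}.$$
This vanishes if $L=1$. Otherwise $\nu L-\sigma=\rho$ and it equals $1-1/L<1$.
\end{proof}

We now rescale the variables of integration. Let $s=(s_0,s')\in\R\times\R^g$ be given by
$$s_0=qy^{-1/2}x',\qquad s'=qM^{1/2}u'.$$
Then $\delta^2\rho=q^2y+s_0^2$ and $\delta^2\sigma=|s'|^2$. Therefore
\begin{equation}\label{eqL}
L=\max\left(1,\frac{q^2y+|s|^2}m\right),\qquad dx'\,du'=q^{-n}(\det T_0)^{-1/2}ds.
\end{equation}

\begin{lemma}\label{lemOneTerm}
We have $(\det M)^{-k/2}\psi_{M,l}^*(\gamma\tau,z/j)\ll K_1+K_2$, where
$$K_1=L^{-k/2}\,\mathbf 1_{c^2y<L},\qquad K_2=L^{1-k/2}\,\frac{\delta\,q^{1/2}m^{1/2}}{1+|s_0|}\,\frac{J_M(2m)}{(\det M)^{k/2}}.$$
\end{lemma}

\begin{proof}
If $N<1$, then $c^2y\leq\rho<L$. Lemma \ref{lemHeight} and \eqref{eqTrivial} give the bound $K_1$.

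If $N\geq1$, we apply Lemma \ref{lemHorocycle}. By \eqref{eqSizey} and \eqref{eqSizes},
$$\det(M)B^2\ll y\left(\frac L\rho+\frac1{c^2y}+\frac\sigma{c^2\rho y}\right)\leq\frac1{c^2}\left(L+\frac{\rho+\sigma}\rho\right),$$
where we used $c^2y\leq\rho$. Since $1\leq(\rho+\sigma)/\rho\leq\nu L/\rho$ and $y\gg1$, we get
$$\det(M)B^2\ll\frac{L^2\nu}{c^2\rho}=\frac{L^2m}{c^2(q^2y+s_0^2)}\ll\frac{L^2m}{c^2(1+|s_0|)^2}.$$
We have $q^{3/2}/|c|=\delta q^{1/2}$ and $N\leq m$. Together with Lemma \ref{lemHeight}, this gives the bound $K_2$.
\end{proof}

The functions $K_1$ and $K_2$ only depend on $w$, $|c|$, $\delta$ and $s$. We insert them in \eqref{eqAbsolute}. For fixed $c$ and $\delta$, we extend the sums by positivity to all $d\in\Z$ and all $l\in\delta^{-1}\Z^g$. As $l$ and $u$ vary, the point $u'$ covers $\R^g$ exactly $q^g$ times. As $d$ and $x$ vary, the point $x'$ covers $\R$ exactly $|c|$ times. Since $|c|q^g\cdot q^{-n}=1/\delta$, Equation \eqref{eqL} gives
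\begin{equation}\label{eqTwoSums}
\sum_w|\mathcal B(T_w)|\ll\Sigma_1+\Sigma_2,\qquad\Sigma_i:=\sum_w\sum_{c,\delta\geq1}\frac1\delta\int_{\R^n}K_i\,ds.
\end{equation}
We split both sums into the ranges $L_0\leq L<2L_0$, where $L_0=1,2,4,\dots$, and we write $X=mL_0$. By \eqref{eqSizey} and \eqref{eqL}, in such a range we have
\begin{equation}\label{eqRanges}
|s|\ll X^{1/2},\qquad q|w|\ll X^{1/2}.
\end{equation}

\subsection{Short horocycles}
In $\Sigma_1$, we have the additional condition $c|w|\ll L_0^{1/2}$. There are $O(L_0^{n/2})$ such pairs $(c,w)$. By \eqref{eqRanges}, the $\delta$-sum is $O(X^\epsilon)$ and the $s$-integral is over a set of volume $O(X^{n/2})$. Hence
\begin{equation}\label{eqSigmaOne}
\Sigma_1\ll\sum_{L_0}L_0^{n/2-k/2}X^{n/2+\epsilon}\ll m^{n/2+\epsilon}\sum_{L_0}L_0^{n-k/2+\epsilon}\ll m^{n/2+\epsilon},
\end{equation}
because $k>2n$.

\subsection{Long horocycles}
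In $\Sigma_2$, we start with the $w$-sum. Lemma \ref{lemSumW} is uniform in $\tau$, so we can apply it inside the integral defining $J_M$. This gives
\begin{align*}
\sum_{|w|\ll X^{1/2}/q}\frac{J_{M_w}(2m)}{(\det M_w)^{k/2}}&\ll X^{n/4+\epsilon}q^{-n/2}\int_{1/2}^{2m}Y^{n/4-2}dY\\
&\ll X^{n/4+\epsilon}q^{-n/2}\big(1+m^{n/4-1}\big).
\end{align*}
For $n=4$ the integral is a logarithm, which is absorbed in $X^\epsilon$. The $s$-integral is
$$\int_{|s|\ll X^{1/2}}\frac{ds}{1+|s_0|}\ll X^{(n-1)/2+\epsilon}.$$
The factor $\delta$ in $K_2$ cancels the factor $1/\delta$ in \eqref{eqTwoSums}. Since $n\geq3$, the remaining sum over $c$ and $\delta$ is
$$\sum_{c\delta\ll X^{1/2}}(c\delta)^{1/2-n/2}\ll X^\epsilon.$$
In total, we get
\begin{align*}
\Sigma_2&\ll m^{1/2}\big(1+m^{n/4-1}\big)\sum_{L_0}L_0^{1-k/2}X^{3n/4-1/2+\epsilon}\\
&\ll\big(m^{3n/4+\epsilon}+m^{n-1+\epsilon}\big)\sum_{L_0}L_0^{3n/4+1/2-k/2+\epsilon}.
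\end{align*}
The last sum converges, because $k/2>n>3n/4+1/2$. With \eqref{eqTwoSums} and \eqref{eqSigmaOne}, this proves Proposition \ref{proNonDiagonal}. The proofs of Theorems \ref{thmFour} and \ref{thmGeneral} are now complete.

\begin{remark}
We took absolute values in the sum over $w$ and in the Fourier integral of Lemma \ref{lemHeight}. To reach \eqref{eqConjecture} in degree 3 by this method, one would have to find an additional saving of $m^{1/4}$ in these two places.
\end{remark}

\appendix
\section{Hyperplane sections of a quadratic form}\label{appSections}
We prove here the count used in Lemma \ref{lemSumW}. The argument is the classical reduction of primitive representations in codimension one to a quadratic congruence, which goes back to Gauss for ternary forms.

\begin{lemma}\label{lemSections}
Let $T_0\in\mathcal P_n$ and $M\in\mathcal P_g$. The number of primitive $w\in\Z^n$ such that $M_w$ is $\GL_g(\Z)$-equivalent to $M$ is $O_{T_0,\epsilon}(\det(2M)^\epsilon)$.
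\end{lemma}

\begin{proof}
For such a $w$, there is $U\in\GL_n(\Z)$ with last row $w^t$ such that $T=T_0[U^{-1}]$ has upper left block $M$. We write $T$ as in \eqref{eqT}. Adding an integral combination of the first $g$ columns of $U^{-1}$ to the last one does not change $w$ or $M$, and it changes $R$ by an arbitrary element of $2M\Z^g$. So we can assume that $R$ lies in a fixed system of representatives of
$$A=\Z^g/2M\Z^g.$$
The entry $t$ is determined by $M$, $R$ and $\det T=\det T_0$. The matrix $T$ determines $U$ up to the finite group $\Aut(T_0)$. It is therefore enough to count the classes $R\in A$ that occur.

Let $D=\det(2M)=\#A$ and $D_0=\det(2T_0)$. The group $A$ carries the bilinear form
$$\beta(R,R')=R^t(2M)^{-1}R'\in\Q/\Z.$$
From $D_0=D(2t-(2M)^{-1}[R])$, we see that every class that occurs satisfies
\begin{equation}\label{eqCongruence}
\beta(R,R)\equiv-D_0/D\bmod1.
\end{equation}
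Suppose that there is a solution $R$ and fix it. Its order in $A$ is a multiple of the order of $D_0/D$ in $\Q/\Z$, so it is at least $D/D_0$. Hence $R$ generates a subgroup of some index $\iota\leq D_0$.

Let $R'$ be any solution of \eqref{eqCongruence}. Then $\iota R'=xR$ for an integer $0\leq x<D$. Evaluating $\beta$ on both sides, we get
$$x^2\equiv\iota^2\bmod D/\gcd(D,D_0).$$
This has $O_{D_0,\epsilon}(D^\epsilon)$ solutions $0\leq x<D$. Since $A$ is generated by $g$ elements, each $x$ comes from at most $\iota^g\leq D_0^g$ classes $R'$. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BoechererKohnen}
S. B\"ocherer and W. Kohnen, \emph{Estimates for Fourier coefficients of Siegel cusp forms}, Math. Ann. \textbf{297} (1993), 499--517.

\bibitem{ChenevierTaibi}
G. Chenevier and O. Ta\"ibi, \emph{Discrete series multiplicities for classical groups over $\Z$ and level 1 algebraic cusp forms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{131} (2020), 261--323.

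\bibitem{DukeImamoglu}
W. Duke and \"O. Imamo\u{g}lu, \emph{Siegel modular forms of small weight}, Math. Ann. \textbf{310} (1998), 73--82.

\bibitem{GunKumar}
S. Gun and N. Kumar, \emph{A note on Fourier--Jacobi coefficients of Siegel modular forms}, arXiv:1302.0410.

\bibitem{Ikeda}
T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. \textbf{154} (2001), 641--681.

\bibitem{KatsuradaKawamura}
H. Katsurada and H. Kawamura, \emph{A certain Dirichlet series of Rankin--Selberg type associated with the Ikeda lifting}, J. Number Theory \textbf{128} (2008), 2025--2052.

\bibitem{Kitaoka}
Y. Kitaoka, \emph{Fourier coefficients of Siegel cusp forms of degree two}, Nagoya Math. J. \textbf{93} (1984), 149--171.

\bibitem{Klingen}
H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge University Press, 1990.

\bibitem{Kohnen92}
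W. Kohnen, \emph{Estimates for Fourier coefficients of Siegel cusp forms of degree two, II}, Nagoya Math. J. \textbf{128} (1992), 171--176.

\bibitem{Kohnen93}
W. Kohnen, \emph{Jacobi forms and Siegel modular forms: recent results and problems}, Enseign. Math. \textbf{39} (1993), 121--136.

\bibitem{Kohnen11}
W. Kohnen, \emph{On the growth of the Petersson norms of Fourier--Jacobi coefficients of Siegel cusp forms}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem{KohnenSengupta}
W. Kohnen and J. Sengupta, \emph{Ramanujan--Petersson conjecture for Fourier--Jacobi coefficients of Siegel cusp forms in the Maass space}, Bull. Lond. Math. Soc. \textbf{49} (2017).

\bibitem{KohnenSkoruppa}
W. Kohnen and N.-P. Skoruppa, \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}, Invent. Math. \textbf{95} (1989), 541--558.

\bibitem{KumarPaul}
B. Kumar and B. Paul, \emph{Ramanujan--Petersson conjecture for Fourier--Jacobi coefficients of Siegel cusp forms}, Bull. Lond. Math. Soc. \textbf{53} (2021).

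\bibitem{PPSS}
B. Paul, A. Pitale, A. Saha and R. Schmidt, \emph{An explicit refined Gan--Gross--Prasad identity for Fourier--Jacobi periods of degree 2 Siegel cusp forms}, arXiv:2608.26007.

\bibitem{PoorYuen}
C. Poor and D. S. Yuen, \emph{Dimensions of spaces of Siegel modular forms of low weight in degree four}, Bull. Austral. Math. Soc. \textbf{54} (1996).

\bibitem{WangYi}
H. Wang and S. Yi, \emph{An unconditional $5/12$ saving for Fourier coefficients of Siegel cusp forms of degree two}, arXiv:2612.27136.

\bibitem{Yamazaki}
T. Yamazaki, \emph{Rankin--Selberg method for Siegel cusp forms}, Nagoya Math. J. \textbf{120} (1990), 35--49.

\end{thebibliography}

\end{document}
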